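\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\sS}{\mathcal S}
\newcommand{\hull}{\langle\mathcal S\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Qb}{\overline Q}

\title{The scaling $K/(1-\rho)$ for switched networks at every load,\\ and the optimal delay on perfect graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study single-hop switched networks with Poisson arrivals at load $\rho<1$. Suppose there are $N$ queues, at most $K$ can be served at once, and the capacity region has $J$ facets. We give a policy whose mean total queue size is $O(K\log(JN)\log^4N/(1-\rho))$, uniformly over networks, loads and arrival rates. Hence, for every network with polynomially many facets, the optimal scaling is $K/(1-\rho)$ up to a polylogarithmic factor in $N$, in every joint regime of size and load. For every perfect interference graph, however many facets it has, we show that the optimal worst-case mean delay is $t/(1-\rho)$ up to such a factor. Here $2t$ is the order of the largest induced cocktail party graph. The proof shows that integrality of the capacity region allows large fluctuations of the arrivals to be offset by small changes in the backlog.
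\end{abstract}

\section{Introduction}

In a switched network, $N$ queues compete for service in discrete time. A finite set $\sS$ lists the groups of queues that may be served together, and a scheduling policy picks one group in each slot. Input-queued switches and wireless networks with interference are the standard examples.

Shah, Walton and Zhong \cite{SWZ} asked how small the mean total queue size can be made, and how this minimum depends on $\sS$ and on the load $\rho$. They constructed a policy with mean total queue size at most
\begin{equation}\label{eq:swz}
\frac{J}{2(1-\rho)}+K(N+2).
\end{equation}
Here $J$, the \emph{rank}, is the number of inequalities that describe the capacity region, and $K$ is the size of the largest schedule. In the other direction, traffic concentrated on one largest schedule creates $K$ separate queues of load $\rho$. So the worst-case scaling is never better than $K/(1-\rho)$.

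For an $n$-port switch, $J=2n$ and $K=n$, and the two bounds agree up to a constant as $\rho\to1$. In general they leave two gaps, and \cite{SWZ} points out both. The first concerns structure: $J$ may be far larger than $K$, and even larger than $N$. The second concerns load: the additive term in \eqref{eq:swz} dominates unless $1-\rho$ is polynomially small in $N$. Later work on the second gap has concentrated on the switch with uniform traffic.

We close both gaps, up to logarithmic factors, for all networks of polynomial rank. Our main result, Theorem~\ref{thm:main}, gives for every network and every arrival-rate vector a policy with mean total queue size at most
\begin{equation}\label{eq:intro}
\frac{C\,K\log(2JN)\log^4(2N)}{1-\rho},
\end{equation}
where $C$ is an absolute constant. There is no additive term, and no relation between $\rho$ and $N$ is assumed. The policy is implemented by linear programs of polynomial size. For the switch, \eqref{eq:intro} is $O(n\log^5n/(1-\rho))$ for all loads and all traffic matrices. Up to the logarithms, this is the scaling conjectured in \cite{STZ11}.

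The first power of $\log J$ in \eqref{eq:intro} is necessary. Because our bound has exactly this power, it also determines the optimal delay for a large class of networks of exponential rank. Let the interference graph be perfect. Let $t$ be the largest number such that some $2t$ vertices induce a complete graph minus a perfect matching. Theorem~\ref{thm:perfect} shows that for $\rho\ge0.9$ the optimal worst-case mean delay lies between constant multiples of
\[
\frac{t}{1-\rho}\qquad\text{and}\qquad\frac{t\log^5(2N)}{1-\rho}.
\]
Thus a single family of induced subgraphs accounts for all large delays on perfect graphs.

The bound \eqref{eq:swz} comes from a continuous model, in which the capacity region could be any packing polytope. Our analysis uses the fact that its vertices are integral. Take a set of packets that loads the bottleneck constraints equally, up to an error $\Delta$. After normalization, this set is the mean of a random schedule. A schedule never exceeds a constraint, so the \emph{variance} of its usage of a constraint is at most the \emph{mean} slack. We obtain a random linear combination of the packets, with coefficients of variance about one, whose effect on each bottleneck is only about $\sqrt\Delta$.

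Next we show that a random sample can contain such a combination only if the constraint matrix is close to having low rank. This allows us to select from a larger sample with error about $\sqrt{\Delta\log J}$, times a polylogarithmic factor in $N$. The resulting recursion has a fixed point that is linear in $\log J$. The policy applies the low-rank structure on a dyadic sequence of time scales.

\subsection{Organization}
Section~\ref{sec:model} sets up the model, and Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:tools} collects the results on random vectors that we need. Section~\ref{sec:main} describes the policy, states the main theorem, derives the optimality results and then proves the theorem. Section~\ref{sec:disc} lists open problems. Auxiliary lemmas are proved in the appendices.

\subsubsection*{Notation}
Inequalities, absolute values, positive parts, products, quotients and square roots of vectors are taken componentwise. We write $\|x\|_1=\sum_i|x_i|$, and $\one$ for the all-ones vector. Logarithms are natural unless a base is shown. The letter $C$ denotes an absolute constant that may change from line to line. Numbered constants are absolute, fixed and at least $1$.

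\section{Switched network model}\label{sec:model}

\subsection{Queueing dynamics and stochastic model}
We use the model of \cite{SWZ}. The set $\sS\subset\{0,1\}^N$ contains the unit vectors and is closed under passing to subschedules. In slot $\tau$, queue $i$ receives $a_i(\tau)$ packets, which we call packets of type $i$. These numbers are independent and Poisson with means $\lambda_i$. The network starts empty, and
\[
Q(\tau+1)=[Q(\tau)-\sigma(\tau)]^++a(\tau),\qquad \sigma(\tau)\in\sS .
\]
A policy chooses $\sigma(\tau)$ from past arrivals. It may use $\lambda$ and independent randomness. Its mean total queue size is
\[
\Qb=\limsup_{T\to\infty}\frac1T\sum_{\tau<T}\E\|Q(\tau)\|_1 .
\]
Following Little's law, we call $\Qb/\|\lambda\|_1$ its mean delay. For an interval $I$ of slots, $A(I)$ is the vector of arrivals during $I$.

\subsection{Useful quantities}
The capacity region is the convex hull $\hull$ of $\sS$. Write it as
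\[
\hull=\{x\in\RR_+^N:Rx\le\one\},\qquad R\in[0,1]^{J\times N}.
\]
The entries of $R$ are at most $1$ because the unit vectors are schedules. We count any necessary constraints $x_i\le1$ among the rows. This adds at most $N$ to the rank as defined in \cite{SWZ}. Let $R_j$ be row $j$ and $r_i$ be column $i$. Put
\[
\rho(x)=\max_jR_jx,\qquad K=\max_{\sigma\in\sS}\|\sigma\|_1 .
\]
Then $\rho(x)\le\|x\|_1\le K\rho(x)$ for $x\ge0$. The load is $\rho=\rho(\lambda)\in(0,1)$. We set
\[
\eps=1-\rho,\qquad s=\one-R\lambda,\qquad\text{so that }\eps\le s_j\le1 .
\]
As in \cite{SWZ}, optimal scaling refers to the worst arrival rates of a given load. We define
\[
Q^*(\sS,\rho)=\sup_{\rho(\lambda)=\rho}\ \inf_{\text{policies}}\Qb,
\qquad
D^*(\sS,\rho)=\sup_{\rho(\lambda)=\rho}\ \inf_{\text{policies}}\frac{\Qb}{\|\lambda\|_1}.
\]

\subsection{Motivating examples}
In an $n$-port input-queued switch, the schedules are the matchings of the complete bipartite graph. Here $N=n^2$, $K=n$ and $J=2n$.

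In the independent-set model of a wireless network, the queues are the vertices of a graph $G$ and the schedules are its independent sets. Then $K$ is the independence number. If $G$ is perfect, the rows of $R$ can be taken to be the indicators of the maximal cliques. Conversely, every capacity region described by a $0$--$1$ matrix $R$ arises from a perfect graph in this way \cite{Chv}.

\section{Related works}\label{sec:related}

The maximum weight policy of Tassiulas and Ephremides \cite{TE} has the general bound $O(N/\eps)$. The batching policy of Neely, Modiano and Cheng \cite{NMC} achieves $O(n\log n/\eps^2)$ in the switch. Batching obtains a logarithmic dependence on the number of constraints by waiting until every constraint has averaged out, and this wait costs a second factor of $1/\eps$. The difficulty in \eqref{eq:intro} is to keep the logarithmic dependence with only one such factor.

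Shah, Tsitsiklis and Zhong \cite{STZ11} conjectured the scaling $n/\eps$ for the switch. In heavy traffic it follows from \eqref{eq:swz}, and Maguluri and Srikant \cite{MS} proved it there for the maximum weight policy. For uniform traffic in intermediate regimes, successive bounds, up to logarithms, were $n^{3/2}/\eps$ for $\eps\le1/n$ \cite{STZ16}, $n/\eps^{4/3}$ \cite{XZ}, and $n^{5/4}/\eps$ for $\eps\le n^{-3/4}$ \cite{WS}.

The closest recent result is due to Ameen and Wang \cite{AW}. For uniform traffic and each fixed $\delta>0$, they obtain $O(n\log(n/\eps)/\eps^{1+\delta})$. Their policy, like ours, uses nested time blocks and reserves a random part of the arrivals for later stages. Their analysis, like that of \cite{XZ}, rests on regular factors of random bipartite multigraphs. Both papers take Bernoulli arrivals, whereas we keep the Poisson arrivals of \cite{SWZ}.

Several of our tools come from other areas. Lemma~\ref{lem:cancel} is a form of the estimates for the cut norm of a random submatrix in \cite{AFKK,RV}. Splitting a matrix into a low-rank part and a small remainder is familiar from work on discrepancy and private query release \cite{NTZ}. Our selection rule corrects each error with a fresh subsample, as in the golfing scheme of Gross \cite{Gross}. The clearing rule is a derandomized rounding in the style of Young \cite{Young}. At very high loads we emulate fractional service rates, as \cite{SWZ} does.

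\section{Balancing in random samples}\label{sec:tools}

We first recall four standard facts. Throughout, the $g_p$ are independent uniform signs.

\medskip\noindent
\textbf{Symmetrization and contraction} (\cite{LT}, Lemma 6.3 and Theorem 4.12). Consider a finite-dimensional space with a seminorm $\|\cdot\|$ and dual ball $\mathcal B^*$. Let $(V_p)$ be finitely many independent bounded random vectors, or the points of a finite Poisson process with bounded support. Then
\begin{align}
\E\Big\|\sum_pV_p-\E\sum_pV_p\Big\|&\le2\,\E\Big\|\sum_pg_pV_p\Big\|,\label{eq:sym}\\
\E\max_{|z_p|\le1}\Big\|\sum_pz_pV_p\Big\|&\le\sup_{u\in\mathcal B^*}\E\sum_p|u\cdot V_p|+2\,\E\Big\|\sum_pg_pV_p\Big\|.\label{eq:zon}
\end{align}
To get \eqref{eq:zon}, write the maximum as $\sup_u\sum_p|u\cdot V_p|$, center, symmetrize, and remove the absolute values by contraction. Symmetrization applies to Poisson processes because, given the union of two independent copies, the points are assigned to the copies by fair coins.

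\medskip\noindent
\textbf{Maxima of Rademacher sums.} For vectors $w_1,\dots,w_k$,
\begin{equation}\label{eq:max}
\E\max_l|w_l\cdot g|\le\sqrt{2\log(2k)}\,\max_l\|w_l\|_2 .
\end{equation}

\noindent
\textbf{Grothendieck's inequality} \cite{Pis}. For a real matrix $(G_{pp'})$ and vectors $x_p,y_{p'}$ in the unit ball of a Hilbert space,
\begin{equation}\label{eq:groth}
\Big|\sum G_{pp'}\langle x_p,y_{p'}\rangle\Big|\le2\max_{|z_p|,|z'_{p'}|\le1}\sum G_{pp'}z_pz'_{p'} .
\end{equation}

\noindent
\textbf{Poisson concentration} (\cite{RB}, Corollary 2). Let $X_i$ be independent Poisson variables with means $\nu_i$, and let $Y=\|\sum_i(X_i-\nu_i)r_i\|$. Suppose $\sum_i\nu_i(u\cdot r_i)^2\le v$ for all $u\in\mathcal B^*$, and $\|r_i\|\le\beta$ for all $i$. Then
\begin{equation}\label{eq:conc}
\Pp\big(Y>2\E Y+C\sqrt{vx}+C\beta x\big)\le e^{-x}\qquad(x>0).
\end{equation}

A \emph{$q$-subset} of a finite set contains each element independently with probability $q$. The next lemma limits how much the vectors in a random subset can cancel one another, even when the coefficients are chosen after seeing the subset.

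\begin{lemma}\label{lem:cancel}
Let $(v_p)_{p\in X}$ be finitely many vectors in a Hilbert space. Put $a^2=\sum_p\|v_p\|^2$ and $b=\max_{|z_p|\le1}\|\sum_pz_pv_p\|$. Let $U$ be a $q$-subset of $X$. Let $\zeta_p$ be real random variables with $\zeta_p=0$ for $p\notin U$ and $\E[\zeta_p^2\mid U]\le1$. Then
\[
\Big|\E\sum_{p\ne p'}\zeta_p\zeta_{p'}\langle v_p,v_{p'}\rangle\Big|\le8q^2b^2+32q^{3/2}ab .
\]
\end{lemma}

Consequently, if random subsets do nearly cancel, then every vector is approximately a combination of the whole family with small coefficients.

\begin{lemma}\label{lem:repr}
Let $(r_p)_{p\in X}$ be finitely many vectors in $\RR^J$, and let $U$ and $\zeta$ be as in Lemma~\ref{lem:cancel}. Suppose that for some numbers $\beta_j>0$,
\[
\E\zeta_p^2\ge q/8\quad(p\in X),\qquad \E\Big(\sum_p\zeta_pr_p\Big)_j^2\le\beta_j\quad(j\le J).
\]
Then there are $Z\in\RR^{X\times X}$ and vectors $e_k\in\RR^J$ such that $r_k=\sum_pZ_{pk}r_p+e_k$ for all $k\in X$, and
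\[
\sum_kZ_{pk}^2\le Cq\quad(p\in X),\qquad\sum_k(e_k)_j^2\le C\beta_j/q\quad(j\le J).
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:bal}.

\section{Main result: a policy and its performance}\label{sec:main}

\subsection{A policy for switched networks}\label{sec:policy}

\subsubsection*{Parameters}
Delete the queues with $\lambda_i=0$, and then the redundant rows of $R$. A facet is determined by $N$ of its vertices, so now $J\le2^{N^2}$. Put
\[
M=\max(N,M_0),\quad \ell=\log M,\quad h=\log(JM),\quad
\Delta=C_3h\ell^3,\quad W=\lceil C_4h\ell^4/\eps\rceil .
\]
The constants $C_0,\dots,C_4$ are fixed in that order in the proof. The absolute integer $M_0$ is chosen last, and we use without comment that $M$ is large. In particular,
\begin{equation}\label{eq:sizes}
2\le\ell\le h\le M^3,\qquad 2\le\eps W\le M^4 .
\end{equation}

We identify a set of packets with its vector of counts, and write $r_p$ for the column of the type of packet $p$. A \emph{sample of size $D$} has independent Poisson counts with mean vector $D\lambda$.

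\begin{definition}
Let $\alpha\ge0$ and $b\in\RR_+^J$. An \emph{$(\alpha,b)$-proxy} for $x\in\RR^N$ is a vector $z\in\RR^N$ with
\[
|z|\le\alpha\lambda\qquad\text{and}\qquad|R(x-z)|\le b .
\]
\end{definition}

A proxy loads the constraints almost as $x$ does, but amounts to at most $\alpha$ slots of traffic of each type. Finding one is a linear program. We always choose it by a fixed deterministic rule.

The policy is built from three components.

\subsubsection*{The selection rule}
The input is a sample of size $D>h$ and a vector $f\in[\frac14,\frac34]^N$. The aim is to select a subset that loads the constraints almost exactly as $Df\lambda$ does.

Let $D_k=2^{-k}D$, and let $k^*$ be the first $k$ with $D_k\le h$. Independently give each packet the label $k\ge1$ with probability $2^{-k}$. Set $z^0=0$. For $k=1,\dots,k^*$ do the following.
\begin{enumerate}
\item Put $\nu^k=D_kf\lambda-z^{k-1}$. Select each packet of label $k$ and type $i$ independently with probability $\nu_i^k/(D_k\lambda_i)$. Call the selected set $B^k$.
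\item Let $z^k$ be a $\big(\frac{D_k}{8},\ \frac{D_k}{16}s+\frac{\Delta}{80\ell}\one\big)$-proxy for $B^k-\nu^k$. If there is none, set $z^k=0$ and say that the selection \emph{fails}.
\end{enumerate}
The output is $B=\sum_kB^k$. Since $|z^{k-1}|\le D_k\lambda/4$, the probabilities in the first step lie in $[0,1]$.

\subsubsection*{The plan}
Divide time into \emph{periods} $I_1,I_2,\dots$ of length
\[
T_0=\begin{cases}W&\text{if }\eps\ge M^{-14},\\ \lceil W/(\eps M^{10})\rceil&\text{if }\eps<M^{-14}.\end{cases}
\]
Let $m=\lceil14\log_2M\rceil+2$, so that $m\le21\ell$, and put $w=W/(16m)$. For $0\le k\le m$, divide time into consecutive \emph{blocks of level $k$}, of length $T_k=2^kT_0$.

When a block $I$ of level $k<m$ ends, let $z_I$ be a $(w,\,T_ks/(24m))$-proxy for $A(I)-T_k\lambda$. At level $m$, use $0$ in place of $w$, so that $z_I=0$. If the required proxy does not exist, set $z_I=0$ and say that $I$ \emph{fails}.

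For a block $I$ with halves $I'$ and $I''$, put $d_I=z_{I'}+z_{I''}-z_I$. Let $I(u,k)$ be the level-$k$ block immediately before the one containing $I_u$. Define $\xi_0=0$ and
\begin{equation}\label{eq:plan}
\xi_u=\xi_{u-1}+z_{I_u}-\sum_{k=1}^m2^{-k}d_{I(u,k)},\qquad P_u=A(I_u)-\xi_u+\xi_{u-1},
\end{equation}
omitting the terms for which $I(u,k)$ does not exist. The vector $\xi_u$ is the intended deviation of the backlog from its usual level, and $P_u$ is the service to be delivered on account of period $u$. When two blocks merge, their proxies are replaced by a single one. The difference $d_I$ is then released evenly over the next block.

\subsubsection*{The clearing rule}
The following lemma is proved, with an explicit greedy rule, in Appendix~\ref{app:queue}.

\begin{lemma}\label{lem:clear}
A set of packets $x$ with $\rho(x)\le M^{20}$ can be served in at most $\rho(x)+Ch\ell$ slots. Each slot requires one decomposition of a point of $\hull$ into at most $N+1$ schedules.
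\end{lemma}

\subsubsection*{The policy when $\eps\ge M^{-14}$}
At the end of period $u$, apply the selection rule to the arrivals of that period, with $D=W$ and $f=\frac12\one-\xi_{u-1}/(W\lambda)$. Lemma~\ref{lem:plan} shows that this $f$ is admissible. Call the output $B_u$. \emph{Batch $u$} consists of $B_u$ and the unselected packets of period $u-1$.

In the first $W-1$ slots of period $u+1$, run the clearing rule on batch $u$. Move any packets of the batch that remain to an overflow buffer. In the last slot, serve one overflow packet, if there is one.

\subsubsection*{The policy when $\eps<M^{-14}$}
Put $\widehat P_u=[P_u]^+$ if $\rho([P_u]^+)\le(1-\eps/2)T_0$. Otherwise put $\widehat P_u=T_0\lambda$ and call $P_u$ \emph{rejected}. Let $\widehat P_0=P_0=T_0\lambda$. During period $u+1$, offer service at the rate
\[
y=\widehat P_u/T_0+\frac{\eps}{2N}\one\in\hull .
\]
To do this, write $y=\sum_l\alpha_l\sigma^l$ as a convex combination of at most $N+1$ schedules. Give each schedule a credit, starting from zero. In each slot, add $\alpha_l$ to credit $l$ for every $l$, use a schedule with the largest credit, and subtract $1$ from that credit. After each slot the credits exceed $-1$ and sum to zero. Hence, over any subinterval of the period, the service offered to queue $i$ is within $2N$ of $y_i$ times the length.

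\medskip
This completes the description. Apart from labeling and selecting packets, each slot requires $O(\ell)$ linear programs with $N$ variables and $O(J+N)$ constraints, and at most one Carath\'eodory decomposition in $\hull$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every switched network and every $\lambda$ with $\rho=\rho(\lambda)<1$, the policy above satisfies
\[
\Qb\le C\,(1+\|\lambda\|_1)\,\frac{\log(2JN)\,\log^4(2N)}{1-\rho}.
\]
\end{theorem}

\subsection{Optimality of the policy}

\subsubsection*{Networks of polynomial rank}

\begin{corollary}\label{cor:K}
For every $\sS$ and every $\rho\in(0,1)$,
\[
\frac{\rho K}{2(1-\rho)}\le Q^*(\sS,\rho)\le\frac{CK\log(2JN)\log^4(2N)}{1-\rho}.
\]
\end{corollary}

\begin{proof}
The upper bound follows from Theorem~\ref{thm:main} and $\|\lambda\|_1\le K$. For the lower bound, take $\lambda=\rho\sigma$ with $\sigma\in\sS$ and $\|\sigma\|_1=K$. Each of the $K$ active queues is at least as long as a queue that is served in every slot. Such a queue has long-run mean $\rho(2-\rho)/(2(1-\rho))$.
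\end{proof}

If $J$ is polynomial in $N$ and $\rho\ge1/2$, the two sides differ by a factor $O(\log^5(2N))$. This covers input-queued switches, chordal interference graphs and perfect graphs of bounded clique number.

\subsubsection*{Dependence on the rank}
The \emph{cocktail party graph} $O_t$ is the complete graph on $2t$ vertices with a perfect matching removed. Its queues form $t$ pairs, and a schedule can serve only one pair.

\begin{lemma}\label{lem:cocktail}
On $O_t$, let $\lambda_i=\rho/t$ for all $i$, where $0.9\le\rho<1$. The load is $\rho$, and every policy has $\Qb\ge t/(60\eps)$.
\end{lemma}

\begin{proof}
A maximal clique contains one queue of each pair, so the load is $\rho$. Let $k=\lfloor1/(36\eps^2)\rfloor$. Then $k\ge2$ and $k\ge1/(72\eps^2)$. In a window of $tk$ slots, the two queues of pair $l$ receive independent Poisson numbers $X_l,X_l'$ of packets, with mean $\mu=\rho k\ge1$. The backlog at the end of the window is at least $\sum_l\max(X_l,X_l')-tk$.

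The difference $Y=X_l-X_l'$ has $\E Y^2=2\mu$ and $\E Y^4=2\mu+12\mu^2$. By H\"older's inequality,
\[
\E|Y|\ge(\E Y^2)^{3/2}(\E Y^4)^{-1/2}\ge2\sqrt{\mu/7}\ge\tfrac23\sqrt k .
\]
Since $\E\max(X_l,X_l')=\mu+\E|Y|/2$, the expected backlog is at least
\[
t\big(\sqrt k/3-\eps k\big)\ge t\sqrt k/6\ge t/(60\eps).\qedhere
\]
\end{proof}

For even $K$, take $K/2$ disjoint copies of $O_t$. This network has $N=Kt$, $J=K2^{t-1}$ and $Q^*\ge Kt/(120\eps)$. When $t\ge\log K$, the number $t$ is of order $\log(2JN)$. So the product $K\log(2JN)/(1-\rho)$ in Corollary~\ref{cor:K} cannot be improved, and only the factor $\log^4(2N)$ is in question.

\subsubsection*{Perfect interference graphs}
Let $t(G)$ be the largest $t$ such that $O_t$ is an induced subgraph of $G$. Put $t(G)=1$ if $G$ is complete.

\begin{theorem}\label{thm:perfect}
Let $\sS$ be the family of independent sets of a perfect graph $G$ on $N$ vertices. For all $\rho\in[0.9,1)$,
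\[
\frac{t(G)}{120(1-\rho)}\le D^*(\sS,\rho)\le\frac{C\,t(G)\log^5(2N)}{1-\rho}.
\]
\end{theorem}

\begin{proof}
Write $t=t(G)$. For the lower bound, put the traffic of Lemma~\ref{lem:cocktail} on an induced $O_t$. It has $\|\lambda\|_1\le2$. If $G$ is complete, put all traffic on one queue instead.

For the upper bound we use a theorem of Alekseev \cite{Ale}, which refines a bound of Balas and Yu \cite{BY}. It states that the number of maximal independent sets of a graph is at most one more than the number of its nonempty induced matchings. Induced matchings in the complement of $G$ have at most $t$ edges. So $G$ has at most $(1+\binom N2)^t\le N^{2t}$ maximal cliques. As $G$ is perfect, we may take $J\le N^{2t}$, and then $\log(2JN)\le3t\log(2N)$. Now apply Theorem~\ref{thm:main}, using $\|\lambda\|_1\ge\rho\ge0.9$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The proof has three parts. The first shows that Poisson fluctuations have small proxies, and contains the main idea. The second deduces that the plan respects the capacity constraints. The third bounds the queues.

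\subsubsection*{Part 1. Existence of proxies}

\begin{definition}\label{def:good}
A number $D>0$ is \emph{good} if some randomized rule selects a subset $B$ from a sample $U$ of size $D$ in such a way that
\begin{enumerate}
\item[(i)] $\Pp(p\in B\mid U)\ge1/4$ for every packet $p\in U$; and
\item[(ii)] the error $\Theta=\max_j\big[\,|R_j(B-D\lambda/2)|-s_jD/4\,\big]^+$ satisfies $\E\Theta\le\Delta$.
\end{enumerate}
\end{definition}

We first show that accurate selection from small samples yields proxies for larger samples. We then show that these proxies yield accurate selection from larger samples.

\begin{proposition}\label{prop:proxy}
There are absolute constants $C_0,C_1$, not depending on $C_3$, with the following property. Let $D$ be good, $T\ge C_0\ell D$ and $0\le\nu\le T\lambda$. Let $X_\nu$ have independent Poisson coordinates with mean vector $\nu$. With probability at least $1-M^{-200}$, the vector $X_\nu-\nu$ has a $(C_1\alpha,C_1b)$-proxy, where
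\[
\alpha=\sqrt{\ell TD},\qquad b_j=\sqrt{hT(s_j+\Delta/D)} .
\]
\end{proposition}

\begin{proof}
Let $\|\cdot\|$ be the norm on $\RR^J$ with unit ball $\{Rz+e:|z|\le\alpha\lambda,\ |e|\le b\}$. Its dual ball is
\[
\mathcal B^*=\Big\{u:\ \alpha\sum_i\lambda_i|u\cdot r_i|+\sum_jb_j|u_j|\le1\Big\}.
\]
We must show that $\|R(X_\nu-\nu)\|\le C_1$ with the stated probability. Put $q=D/T$ and let $X$ be a sample of size $T$. For $u\in\mathcal B^*$,
\begin{equation}\label{eq:mean}
\E\sum_{p\in X}|u\cdot r_p|\le T/\alpha=(q\ell)^{-1/2}.
\end{equation}

\emph{Step 1: a balanced combination from integrality.}
Let $U$ be a $q$-subset of $X$. It is a sample of size $D$. Select $B\subset U$ as in Definition~\ref{def:good}, using fresh randomness, and put $\kappa=D/2+\Theta+2$. Since $R_j\lambda=1-s_j$,
\[
0\le\kappa-R_jB\le s_jD+2\Theta+2\qquad\text{for all }j .
\]
So $B/\kappa\in\hull$. Given everything so far, draw a random schedule $\sigma\in\sS$ with mean $B/\kappa$. For each $i$ with $\sigma_i=1$, mark a uniformly chosen type-$i$ packet of $B$. Each packet of $B$ is then marked with probability $1/\kappa$. Define
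\[
\zeta_p=\sqrt\kappa\,\big(\mathbb I[p\text{ is marked}]-1/\kappa\big)\quad(p\in B),\qquad\zeta_p=0\quad(p\in X\setminus B).
\]
Conditionally on $(X,U,B)$, each $\zeta_p$ with $p\in B$ has second moment $1-1/\kappa\in[\frac12,1]$. Also $\sum_p\zeta_pr_p=\sqrt\kappa\,R(\sigma-B/\kappa)$. The variable $1-R_j\sigma$ lies in $[0,1]$, so its variance is at most its mean. Therefore
\begin{equation}\label{eq:key}
\E\Big[\Big(\sum_p\zeta_pr_p\Big)_j^2\ \Big|\ X,U,B\Big]\le\kappa-R_jB\le s_jD+2\Theta+2 .
\end{equation}

\emph{Step 2: representing the columns.}
Let $\Psi=1+2\E[\Theta\mid X]/\Delta$, so that $\E\Psi\le3$. Conditionally on $X$, the hypotheses of Lemma~\ref{lem:repr} hold with $\beta_j=\Psi(s_jD+\Delta)$. This follows from (i), \eqref{eq:key} and $\Delta\ge2$. Note that $\beta_j/q=\Psi b_j^2/h$. We obtain, for $k\in X$,
\begin{equation}\label{eq:rep}
r_k=\sum_{p\in X}Z_{pk}r_p+e_k,\qquad\sum_kZ_{pk}^2\le Cq,\qquad\sum_k(e_k)_j^2\le C\Psi b_j^2/h .
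\end{equation}
Replace each row of $Z$ by the average of the rows of all packets of the same type. This preserves \eqref{eq:rep} and leaves at most $N$ distinct rows.

\emph{Step 3: the expectation.}
By \eqref{eq:rep}, $\sum_kg_kr_k=\sum_p(Zg)_pr_p+\sum_kg_ke_k$. We apply \eqref{eq:max} to both terms, using $\|e\|\le\max_j|e_j|/b_j$. This gives
\[
\E\Big[\Big\|\sum_kg_kr_k\Big\|\ \Big|\ X\Big]\le C\sqrt{q\ell}\,\max_{|z_p|\le1}\Big\|\sum_pz_pr_p\Big\|+C\sqrt\Psi .
\]
Let $\Gamma=\E\|\sum_{k\in X}g_kr_k\|$, which is finite. Take expectations and use \eqref{eq:zon} and \eqref{eq:mean}:
\[
\Gamma\le C\sqrt{q\ell}\,\big((q\ell)^{-1/2}+2\Gamma\big)+C .
\]
Since $q\ell\le1/C_0$, a large enough $C_0$ gives $\Gamma\le C$. The vector $X-T\lambda$ is distributed as the sum of $X_\nu-\nu$ and an independent centered vector. By Jensen's inequality and \eqref{eq:sym},
\[
\E\|R(X_\nu-\nu)\|\le2\Gamma\le C .
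\]

\emph{Step 4: concentration.}
Fix $u\in\mathcal B^*$ and put $v=T\sum_i\lambda_i(u\cdot r_i)^2$. By \eqref{eq:rep} and the triangle inequality,
\[
\Big(\sum_{k\in X}(u\cdot r_k)^2\Big)^{1/2}\le C\sqrt q\sum_{p\in X}|u\cdot r_p|+C\sqrt{\Psi/h}.
\]
The square of the left side has mean $v$. The sum on the right has variance $v$, and its mean is bounded in \eqref{eq:mean}. Hence
\[
v\le Cq\big((q\ell)^{-1}+v\big)+C/h .
\]
For large $C_0$ this gives $v\le C/\ell$. Also $b_j\ge\sqrt{h\Delta}\ge\ell$, so $\|r_i\|\le1/\ell$ for every $i$. Now apply \eqref{eq:conc} with $x=200\ell$.
\end{proof}

\begin{proposition}\label{prop:select}
If $C_3$ is large enough, then every $D\le M^{20}$ is good. Moreover, for $h<D\le M^{20}$ and any $f\in[\frac14,\frac34]^N$, the selection rule fails with probability at most $30\ell M^{-200}$. When it does not fail,
\begin{equation}\label{eq:select}
|R(B-Df\lambda)|\le\frac{D}{16}s+\frac\Delta2\one .
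\end{equation}
\end{proposition}

\begin{proof}
For $D\le h$, take $B=U$. Since $\E e^{R_jU}\le e^{2D}$, we have $\E\max_jR_jU\le\log J+2D$. So $\E\Theta\le4h\le\Delta$, and $D$ is good.

We continue by induction over dyadic ranges of $D$. Let $h<D\le M^{20}$, and suppose that all positive numbers up to $D/2$ are good. The selection rule has $k^*\le30\ell$ stages. Given the earlier stages, $B^k$ has independent Poisson coordinates with mean vector $\nu^k\le D_k\lambda$.

Put $C_2=\max(C_0,64C_1^2)$. Apply Proposition~\ref{prop:proxy} with $T=D_k$ and the good number $D_k/(C_2\ell)$. Then $C_1\alpha\le D_k/8$, and
\[
C_1b_j=C_1\sqrt{hD_ks_j+C_2h\ell\Delta}\le\frac{D_ks_j}{16}+4C_1^2h+C_1\sqrt{C_2C_3}\,h\ell^2 .
\]
For large $C_3$, the last two terms total at most $C_3h\ell^2/80=\Delta/(80\ell)$. So each stage fails with probability at most $M^{-200}$.

The definition of $\nu^k$ gives
\[
B-Df\lambda=\sum_{k=1}^{k^*}(B^k-\nu^k-z^k)+z^{k^*}-D_{k^*}f\lambda .
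\]
If no stage fails, then $|R_j(B-Df\lambda)|\le Ds_j/16+3\Delta/8+2h$. This implies \eqref{eq:select}.

Finally, take $f=\frac12\one$. Each packet is selected in the first stage with probability $1/4$, which gives (i). If the selection does not fail, then $\Theta\le\Delta/2$. In all cases $\Theta\le\|U\|_1+D$, and this variable has $L^2$ norm at most $3M^{21}$. By the Cauchy--Schwarz inequality, failure contributes at most $1$ to $\E\Theta$. So (ii) holds and $D$ is good.
\end{proof}

\subsubsection*{Part 2. Feasibility of the plan}

\begin{lemma}\label{lem:block}
If $C_4$ is large enough, each block fails with probability at most $M^{-200}$.
\end{lemma}

\begin{proof}
Let the block have length $T\ge T_0\ge W$, and put $D=w^2/(C_1^2\ell T)$. Then $T/D\ge(16m)^2\ell\ge C_0\ell$. By \eqref{eq:sizes}, $D\le W^2/T_0\le M^{18}$ in both cases of the definition of $T_0$. So $D$ is good, and Proposition~\ref{prop:proxy} applies with $\nu=T\lambda$. It gives $C_1\alpha=w$ and
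\[
C_1b_j\le C_1\sqrt{hTs_j}+C_1^2\sqrt{h\ell\Delta}\,\frac Tw
\le Ts_j\Big(C_1\sqrt{\frac{h}{\eps W}}+\frac{16C_1^2\sqrt{C_3}\,mh\ell^2}{\eps W}\Big).
\]
Since $\eps W\ge C_4h\ell^4$ and $m\le21\ell$, this is at most $Ts_j/(48m)$ for large $C_4$. That settles the levels below $m$.

At level $m$ we have $T\ge4M^{14}T_0\ge4W/\eps$. The proxy $z$ just found therefore satisfies $|R_jz|\le w\le Ts_j/(48m)$. Hence $0$ is a proxy with the required accuracy.
\end{proof}

\begin{lemma}\label{lem:plan}
For every $u\ge1$ we have $|\xi_u|\le W\lambda/4$. Both $\xi_u$ and $P_u$ are determined by the arrivals in the last $2^{m+1}$ periods. With probability at least $1-(3m+1)M^{-200}$,
\begin{equation}\label{eq:feas}
RP_u\le T_0\big(\one-\tfrac78s\big).
\end{equation}
\end{lemma}

\begin{proof}
Consider the blocks completed by the end of period $u$. By telescoping, $\sum_{v\le u}z_{I_v}$ is the sum of $z_I$ over the maximal completed blocks, plus the sum of $d_I$ over all completed blocks of positive level. There is at most one maximal completed block at each level below $m$, and $z_I=0$ at level $m$.

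Recursion \eqref{eq:plan} has subtracted each of these $d_I$ in full, except for the last completed block of each level. For that block it has subtracted a fraction in $[0,1]$. Hence
\[
|\xi_u|\le mw\lambda+3mw\lambda=W\lambda/4 .
\]
This representation and \eqref{eq:plan} involve only blocks within the last $2^{m+1}$ periods.

For a block $I$ of level $k$, put $e_I=R(A(I)-T_k\lambda-z_I)$. Then $Rd_I=e_I-e_{I'}-e_{I''}$, and
\[
R(P_u-T_0\lambda)=e_{I_u}+\sum_{k=1}^m2^{-k}Rd_{I(u,k)} .
\]
At most $3m+1$ blocks occur on the right. If none fails, the right side is at most $(2m+1)T_0s/(24m)\le T_0s/8$. This gives \eqref{eq:feas}, and Lemma~\ref{lem:block} bounds the probability.
\end{proof}

\subsubsection*{Part 3. Completing the proof}

Rare failures are handled by the following variant of Kingman's bound, proved in Appendix~\ref{app:queue}.

\begin{lemma}\label{lem:over}
Let $\gamma>0$, and let $H_1,H_2,\ldots\ge0$ satisfy $\E H_u^2\le v\le\gamma^2/4$. Suppose that the variables in each residue class modulo $d$ are independent. Put $L_0=0$ and $L_u=[L_{u-1}+H_u-\gamma]^+$. Then
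\[
\limsup_{k\to\infty}\frac1k\sum_{u\le k}\E L_u\le dv/\gamma .
\]
\end{lemma}

In both cases below, $H_u$ is determined by the arrivals and random choices of the last $2^{m+1}+3$ periods. Since $2^m\le8M^{14}$, we may take $d=M^{15}$.

\medskip\noindent
\emph{The case $\eps\ge M^{-14}$.}
Here $h<W\le M^{18}$. The vector $f$ used in period $u$ is independent of the arrivals of that period. So Proposition~\ref{prop:select} applies, with target $Wf\lambda=W\lambda/2-\xi_{u-1}$.

For $u\ge2$, batch $u$ is $x=A(I_{u-1})-B_{u-1}+B_u$. Replacing $B_{u-1}$ and $B_u$ by their targets turns this expression into $P_{u-1}$. By \eqref{eq:select} and \eqref{eq:feas}, with probability at least $1-M^{-199}$,
\[
Rx\le W\big(\one-\tfrac78s\big)+\tfrac18Ws+\Delta\one\le\big((1-\tfrac34\eps)W+\Delta\big)\one .
\]
For $u=1$, the same final bound follows directly from \eqref{eq:select}. For large $C_4$ we have $\Delta+Ch\ell+1\le\frac34\eps W$. Lemma~\ref{lem:clear} then shows that the batch is cleared within $W-1$ slots.

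Let $H_u$ be the number of packets that batch $u$ sends to the overflow buffer. It vanishes outside an event of probability $M^{-199}$, and it is bounded by a Poisson variable of mean at most $2M^{19}$. By Cauchy--Schwarz, $\E H_u^2\le M^{-60}$.

The overflow buffer holds $L_u$ packets at the end of period $u+1$, where $L_u$ is defined with $\gamma=1$. By Lemma~\ref{lem:over}, its long-run mean is at most $1$. Every other packet present during period $u+2$ arrived in period $u$, $u+1$ or $u+2$. Therefore
\begin{equation}\label{eq:case1}
\Qb\le3W\|\lambda\|_1+1 .
\end{equation}

\noindent
\emph{The case $\eps<M^{-14}$.}
The definition of $T_0$ and \eqref{eq:sizes} give
\begin{equation}\label{eq:T0}
M^{10}T_0\le W^2\le M^{14}T_0,\qquad \eps T_0\ge M^4,\qquad \eps^2T_0\ge M^{-10}.
\end{equation}
By Lemma~\ref{lem:plan}, $P_u\ge A(I_u)-T_0\lambda/2$. For a Poisson variable $X$ of mean $\mu$, Markov's inequality applied to $e^{-X}$ gives $\Pp(X\le\mu/2-M)\le e^{-M}$. So $\|[P_u]^+-P_u\|_1\le M^2$ except with probability $Me^{-M}$. Together with \eqref{eq:feas} and \eqref{eq:T0}, this shows that $P_u$ is rejected with probability at most $M^{-199}$.

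Fix a queue $i$. Let $F_u$ be the largest absolute deviation of its arrival count from the mean over the initial segments of period $u$. Put
\[
G_u=[P_u-\widehat P_u]_i^+,\qquad H_u=G_u+3[F_u-W/M]^+,\qquad\gamma=\frac{\eps T_0}{8N}\ge2N .
\]
We take $F_u$, $G_u$, $H_u$ and $L_u$ to be zero for $u\le0$.

By Doob's inequality, $F_u$ has $L^{22}$ norm at most $C\sqrt{T_0}$. Also $G_u\le F_u+W$, and $G_u=0$ unless $P_u$ is rejected. Using \eqref{eq:T0},
\[
\E H_u^2\le CW^2M^{-99}+C(M/W)^{20}\,\E F_u^{22}\le T_0M^{-79}\le\gamma^2/4 .
\]
It follows that $\E H_u\le W/M$. By Lemma~\ref{lem:over}, the long-run mean of $L_u$ is at most $8M^{-63}/\eps\le W/M$.

Let $Y(\tau)$ be the cumulative arrivals to queue $i$ minus its cumulative planned service, where the planned rate in period $u$ is $(P_{u-1})_i/T_0$. By \eqref{eq:plan}, for $u\ge1$,
\[
Y(uT_0)=\big(A(I_u)-T_0\lambda+\xi_{u-1}\big)_i .
\]
Within period $u$, the process $Y$ differs from the linear interpolation of its endpoint values by at most $2F_u$. So throughout that period,
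\[
|Y(\tau)|\le W\lambda_i/4+3F_u+F_{u-1}.
\]

By the queue recursion, $Q_i(\tau)$ is at most $1$ plus the largest excess of arrivals over offered service on an interval $[\tau',\tau)$. Suppose $\tau'$ lies in period $a$ and $\tau$ in period $b$. The service offered on this interval is at least the planned service plus
\[
4\gamma[b-a-1]^+-2N(b-a+1)-\sum_{u=a-1}^{b-1}G_u .
\]
The first term comes from the extra rate $\eps/(2N)$, and the second from rounding rates to schedules. Combining the last two displays, and using $\gamma\ge2N$,
\begin{align*}
Q_i(\tau)&\le W\lambda_i+\frac{8W}M+5N+2\max_{1\le a\le b}\Big(\sum_{u=a-1}^bH_u-\gamma[b-a-1]^+\Big)\\
&\le W\lambda_i+\frac{9W}M+2\,(H_b+H_{b-1}+H_{b-2}+L_{b-3}).
\end{align*}
Take expectations, average over time and sum over the $N\le M$ queues. We get
\begin{equation}\label{eq:case2}
\Qb\le W\|\lambda\|_1+17W .
\end{equation}

Since $M_0$ is an absolute constant, $W\le C\log(2JN)\log^4(2N)/\eps$. So \eqref{eq:case1} and \eqref{eq:case2} prove Theorem~\ref{thm:main}.\hfill$\square$

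\section{Discussion}\label{sec:disc}

For networks of polynomial rank, the optimal queue size depends on the schedule set only through the size of its largest schedule, up to a polylogarithmic factor. To that accuracy, the order of the limits $\rho\to1$ and $N\to\infty$ does not matter. On perfect graphs, the optimal delay is determined to the same accuracy by the largest induced cocktail party graph.

Our results do not determine the logarithmic factors. For the switch in very heavy traffic, \eqref{eq:swz} remains better by exactly such factors. We do not know whether $O(K\log(2J)/(1-\rho))$ is achievable in every network. By Lemma~\ref{lem:cocktail}, that would be best possible.

Outside the class of perfect graphs, we do not claim that our bound is tight for each network of exponential rank. It would be interesting to find a parameter that plays the role of $t(G)$ there. Finally, our policy is centralized and uses the arrival rates. Proposition~\ref{prop:proxy} is a statement about the capacity region, and it may also help in analyzing simpler policies.

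\appendix

\section{Proofs of Lemmas \ref{lem:cancel} and \ref{lem:repr}}\label{app:bal}

\begin{proof}[Proof of Lemma \ref{lem:cancel}]
Split $X$ into $X_1$ and $X_2$ by independent fair coins. The sum over $p\ne p'$ is four times the average, over such splittings, of the sum over $p\in X_1$ and $p'\in X_2$. Fix a splitting and put $U_k=U\cap X_k$. The sets $U_1$ and $U_2$ are independent.

Given $U$, the variables $\zeta_p$ lie in the unit ball of the conditional $L^2$ space. By \eqref{eq:groth},
\[
\Big|\E\sum_{p\in X_1,\,p'\in X_2}\zeta_p\zeta_{p'}\langle v_p,v_{p'}\rangle\Big|\le2\,\E\max_{|z_p|\le1}\phi\Big(\sum_{p\in U_1}z_pv_p\Big),
\quad\text{where }\ \phi(x)=\sum_{p'\in U_2}|\langle x,v_{p'}\rangle| .
\]
It suffices to bound the last expectation by $q^2b^2+4q^{3/2}ab$.

Put $G_k=\sum_{p\in U_k}g_pv_p$, so that $\E\|G_k\|\le\sqrt q\,a$. Put $b_2=\max_{|z_p|\le1}\|\sum_{p\in U_2}z_pv_p\|$, so that $\phi(x)\le b_2\|x\|$. Condition on $U_2$ and apply \eqref{eq:zon} to the seminorm $\phi$ and the vectors $\mathbb I[p\in U_1]v_p$. This gives
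\[
\E\max_{|z_p|\le1}\phi\Big(\sum_{p\in U_1}z_pv_p\Big)\le qb\,\E b_2+2\,\E\phi(G_1).
\]
Applying \eqref{eq:zon} to the Hilbert norm gives $\E b_2\le qb+2\sqrt q\,a$. By independence,
\[
\E\phi(G_1)=q\,\E\sum_{p'\in X_2}|\langle G_1,v_{p'}\rangle|\le qb\,\E\|G_1\|\le q^{3/2}ab .
\]
These estimates give the required bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:repr}]
For any matrix $Z$, define $e_k=r_k-\sum_pZ_{pk}r_p$. We seek one $Z$ at which all the convex functions
\[
q^{-1}\sum_kZ_{pk}^2\quad(p\in X),\qquad q\beta_j^{-1}\sum_k(e_k)_j^2\quad(j\le J)
\]
are bounded by an absolute constant. By the minimax theorem, it suffices to bound the minimum over $Z$ of each convex combination of them.

Let the weights of the combination be $c_p,\pi_j\ge0$, with total $1$. For $v\in\RR^J$, define
\[
\|v\|_*^2=\min_{z\in\RR^X}\Big\{q^{-1}\sum_pc_pz_p^2+q\sum_j\frac{\pi_j}{\beta_j}\Big(v-\sum_pz_pr_p\Big)_j^2\Big\}.
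\]
This is a positive semidefinite quadratic form. It defines a Hilbert space once we take the quotient by its kernel. The columns of $Z$ can be optimized separately, so the minimum to be bounded is $a^2=\sum_k\|r_k\|_*^2$.

If $|z_p|\le1$ for all $p$, using $z$ itself in the definition gives $\|\sum_pz_pr_p\|_*^2\le1/q$. So Lemma~\ref{lem:cancel} applies with $b\le q^{-1/2}$. Using $z=0$ in the definition gives $\E\|\sum_p\zeta_pr_p\|_*^2\le q$. Expanding this square,
\[
\frac q8\,a^2\le\sum_p\E\zeta_p^2\,\|r_p\|_*^2\le q+8q+32qa .
\]
Hence $a\le300$.
\end{proof}

\section{Proofs of Lemmas \ref{lem:clear} and \ref{lem:over}}\label{app:queue}

\begin{proof}[Proof of Lemma \ref{lem:clear}]
Put $\Phi(x)=\log\sum_je^{R_jx}$, so that $\rho(x)\le\Phi(x)\le\rho(x)+h$.

Suppose first that $\Phi=\Phi(x)\ge4h$. Write $x/\Phi\in\hull$ as the mean of a random schedule $\sigma$ that takes at most $N+1$ values. Each value is supported on the support of $x$, so $\sigma\le x$. Let $\pi_j=e^{R_jx-\Phi}$, which is a probability vector. The variable $1-R_j\sigma$ lies in $[0,1]$ and has mean $\log(1/\pi_j)/\Phi$. Since $e^y\le1+2y$ on $[0,1]$,
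\[
\E e^{\Phi(x-\sigma)}\le e^{\Phi-1}\Big(1+\frac2\Phi\sum_j\pi_j\log\frac1{\pi_j}\Big)\le\exp\Big(\Phi-1+\frac{2h}\Phi\Big).
\]
Serve the value of $\sigma$ that minimizes $\Phi(x-\sigma)$. This lowers $\Phi$ by at least $1-2h/\Phi\ge1/2$.

Repeat until $\Phi<4h$. Suppose this takes $k$ slots, with starting values $\Phi_0>\dots>\Phi_{k-1}\ge4h$. Consecutive values differ by at least $1/2$, so
\[
k\le\Phi_0+2h\sum_{l<k}\frac1{\Phi_l}\le\Phi_0+1+4h\log\Phi_0\le\rho(x)+Ch\ell .
\]

From then on, the remaining set $x'$ satisfies $x'/(4h)\in\hull$ and $\|x'\|_1\le4hN$. The largest schedule in a decomposition of $x'/(4h)$ serves at least a fraction $1/(4h)$ of $x'$. Repeating this step empties the set in at most $4h\log(4hN)+1\le Ch\ell$ further slots.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:over}]
First let $d=1$. We have $L_u^2+2\gamma L_u\le(L_{u-1}+H_u)^2$ and $\E H_u\le\gamma/2$. By independence,
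\[
\E L_u^2+2\gamma\,\E L_u\le\E L_{u-1}^2+\gamma\,\E L_{u-1}+v .
\]
Summing over $u\le k$ gives $\gamma\sum_{u\le k}\E L_u\le kv$.

For general $d$, write $L_u=\max_{0\le a\le u}\sum_{a<b\le u}(H_b-\gamma)$ and split the sum by residue classes. This bounds $L_u$ by the sum of the $d$ recursions formed from the individual classes. Each of these has long-run mean at most $v/\gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale} V. E. Alekseev (2007). An upper bound for the number of maximal independent sets in a graph. \emph{Diskret. Mat.} \textbf{19}(3) 84--88.

\bibitem{AFKK} N. Alon, W. Fernandez de la Vega, R. Kannan and M. Karpinski (2003). Random sampling and approximation of MAX-CSPs. \emph{J. Comput. System Sci.} \textbf{67} 212--243.

\bibitem{AW} T. Ameen and W. Wang (2026). Approaching optimal scaling of queue size for an input-queued switch. arXiv:2610.37521.

\bibitem{BY} E. Balas and C. S. Yu (1989). On graphs with polynomially solvable maximum-weight clique problem. \emph{Networks} \textbf{19} 247--253.

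\bibitem{Chv} V. Chv\'atal (1975). On certain polytopes associated with graphs. \emph{J. Combin. Theory Ser. B} \textbf{18} 138--154.

\bibitem{Gross} D. Gross (2011). Recovering low-rank matrices from few coefficients in any basis. \emph{IEEE Trans. Inform. Theory} \textbf{57} 1548--1566.

\bibitem{LT} M. Ledoux and M. Talagrand (1991). \emph{Probability in Banach Spaces}. Springer, Berlin.

\bibitem{MS} S. T. Maguluri and R. Srikant (2016). Heavy traffic queue length behavior in a switch under the MaxWeight algorithm. \emph{Stoch. Syst.} \textbf{6} 211--250.

\bibitem{NMC} M. Neely, E. Modiano and Y. Cheng (2007). Logarithmic delay for $n\times n$ packet switches under the crossbar constraint. \emph{IEEE/ACM Trans. Netw.} \textbf{15} 657--668.

\bibitem{NTZ} A. Nikolov, K. Talwar and L. Zhang (2013). The geometry of differential privacy: the sparse and approximate cases. In \emph{Proc. 45th ACM STOC} 351--360.

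\bibitem{Pis} G. Pisier (2012). Grothendieck's theorem, past and present. \emph{Bull. Amer. Math. Soc.} \textbf{49} 237--323.

\bibitem{RB} P. Reynaud-Bouret (2003). Adaptive estimation of the intensity of inhomogeneous Poisson processes via concentration inequalities. \emph{Probab. Theory Related Fields} \textbf{126} 103--153.

\bibitem{RV} M. Rudelson and R. Vershynin (2007). Sampling from large matrices: an approach through geometric functional analysis. \emph{J. ACM} \textbf{54}, Art. 21.

\bibitem{STZ11} D. Shah, J. N. Tsitsiklis and Y. Zhong (2011). Optimal scaling of average queue sizes in an input-queued switch: an open problem. \emph{Queueing Syst.} \textbf{68} 375--384.

\bibitem{STZ16} D. Shah, J. N. Tsitsiklis and Y. Zhong (2016). On queue-size scaling for input-queued switches. \emph{Stoch. Syst.} \textbf{6} 1--25.

\bibitem{SWZ} D. Shah, N. S. Walton and Y. Zhong (2014). Optimal queue-size scaling in switched networks. \emph{Ann. Appl. Probab.} \textbf{24} 2207--2245.

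\bibitem{TE} L. Tassiulas and A. Ephremides (1992). Stability properties of constrained queueing systems and scheduling policies for maximum throughput in multihop radio networks. \emph{IEEE Trans. Automat. Control} \textbf{37} 1936--1948.

\bibitem{WS} W. Weng and R. Srikant (2022). An algorithm for improved delay-scaling in input-queued switches. \emph{Queueing Syst.} \textbf{100} 135--166.

\bibitem{XZ} J. Xu and Y. Zhong (2020). Improved queue-size scaling for input-queued switches via graph factorization. \emph{Adv. in Appl. Probab.} \textbf{52} 798--824.

\bibitem{Young} N. E. Young (1995). Randomized rounding without solving the linear program. In \emph{Proc. 6th ACM-SIAM SODA} 170--178.

\end{thebibliography}

\end{document}
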